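\documentclass[11pt]{article}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm}
\usepackage{algorithmic}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\newtheorem{lemma}{Lemma}

\newcommand{\es}{\mathfrak{s}}
\newcommand{\te}{\mathfrak{t}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\dens}{\operatorname{dens}}

\begin{document}

\title{Talking to the referee more than once:\\
The deterministic round complexity of connectivity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Each node of an $n$-node graph knows its neighbors and, in every round, sends $b$ bits to a referee who makes all messages public. This model is also known as the broadcast congested clique. We prove that a deterministic protocol deciding connectivity in $r$ rounds must satisfy $(b+\log n)^{O(r)}\ge n$. With messages of $O(\log n)$ bits, connectivity therefore takes $\Theta(\log n/\log\log n)$ rounds, and the algorithm of Jurdzi\'nski and Nowicki is optimal. More generally, the round complexity is $\Theta(\log n/\log b)$ for all $\log n\le b\le n$. The same holds for bipartiteness. The proof removes one round at a time without increasing the length of later messages. Its main tool is a construction in which arbitrary messages can be kept constant subject only to a linear conservation law.
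\end{abstract}

\section{Introduction}

No processor of a network sees the whole topology. Even to find out whether the network is connected, the processors have to pool what they know. Becker, Matamala, Nisse, Rapaport, Suchan and Todinca~\cite{Becker} proposed to study this cost by adding a \emph{referee}, to whom every node sends short messages. They showed that one message of $O(\log n)$ bits per node is enough to reconstruct any graph of bounded degeneracy. They asked whether connectivity and bipartiteness can be decided in this way, and what is gained by allowing more rounds.

With shared random bits, one round of $O(\log^3 n)$-bit messages decides connectivity~\cite{AGM}. Without randomness, one round requires messages of polynomial length~\cite{RT}. Short deterministic messages must therefore be paid for with rounds. Montealegre and Todinca~\cite{MT} gave an $r$-round protocol with messages of $O(n^{1/r}\log n)$ bits. Jurdzi\'nski and Nowicki~\cite{JN} gave a protocol with $O(\log n/\log\log n)$ rounds and messages of $O(\log n)$ bits. In both, a round shrinks the graph by a factor polynomial in the message length. We show that no deterministic protocol does better.

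\subsection{Our results}

\begin{theorem}\label{th:main}
There is an absolute constant $C$ with the following property. Every deterministic protocol that decides connectivity of $n$-node graphs in $r\ge1$ rounds with $b$-bit messages satisfies
\[
(b+\log n)^{Cr}\ \ge\ n .
\]
This holds even if the protocol only has to be correct on graphs of maximum degree at most $(b+\log n)^C$. The same statements hold for bipartiteness.
\end{theorem}

\begin{corollary}\label{co:tight}
For $\log n\le b\le n$, the deterministic round complexity of connectivity, connected components, spanning forest and bipartiteness is $\Theta(\log n/\log b)$.
\end{corollary}

Thus for fixed $r$ the optimal message length is $n^{\Theta(1/r)}$. With messages of $O(\log^3 n)$ bits, shared randomness reduces the number of rounds from $\Theta(\log n/\log\log n)$ to one. We do not try to optimize $C$, which is very large.

The idea of the proof is the following. We find a set $W$ of $n/\mathrm{poly}(b,\log n)$ nodes such that a rich family of graphs on $W$ can be completed to $n$-node graphs that all have the same first-round messages. A node $p\in W$ keeps its own message constant by taking a suitable set $y_p$ of auxiliary neighbors. These neighbors notice the change, so they must be compensated in turn, and so on.

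This process meets a real obstacle. Suppose that each node $v$ sends $\sum_{u\in N(v)}\psi(v,u)$, where $\psi(v,u)=-\psi(u,v)$. Then the messages in any connected component sum to zero, and in general a change cannot be compensated inside a fixed small component. Compensation can nevertheless travel between components without joining them, because a node can leave one component and enter another. We show that, for \emph{arbitrary} messages, such moves can be organized into a circuit that compensates every change obeying one antisymmetric linear law (Theorem~\ref{th:circuit}). The edges inside $W$ cancel in this law. Hence the completion depends on those edges only through the sets $y_p$, which have short descriptions. The nodes of $W$ can then simulate the remaining rounds, each speaking only for itself.

\subsection{The model}

The input is a simple undirected graph $G$ on $\{1,\dots,n\}$. Node $v$ knows $n$, its identifier and its neighborhood $N_G(v)$. Logarithms are in base $2$.

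\begin{definition}
In each round of a \emph{deterministic protocol}, every node sends a message that is a function of its input and of all the messages of earlier rounds. After the last round, the referee outputs a function of all the messages.
\end{definition}

These functions are arbitrary. With one round this is the model of~\cite{Becker}. With several rounds it is the broadcast congested clique~\cite{DKO}, up to one extra round if the answer is produced by the nodes. All communication goes through the referee: there are no private messages along the edges of $G$.

\subsection{Related work}

For one round, Nelson and Yu~\cite{NY} and Yu~\cite{Yu} proved that $\Omega(\log^3n)$ bits are needed for spanning forest and for connectivity, even with shared randomness. Robinson and Tan~\cite{RT} proved a deterministic lower bound of $\Omega(n^{1/3})$ bits. Holm and Lolck~\cite{HL} gave a deterministic protocol with $n/3+O(\log n)$ bits.

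For several rounds, Pai and Pemmaraju~\cite{PP} proved that $\Omega(\log n/b)$ rounds are needed. This is only a constant when $b\ge\log n$, and we know of no published superconstant bound for connectivity in that range. Assadi, Kol and Zhang~\cite{AKZ} used round elimination to prove $\Omega(\log\log n)$ bounds for maximal matching and maximal independent set. If a node may send different messages to different nodes, connectivity takes $O(1)$ deterministic rounds~\cite{Nowicki}.

Our proof borrows several ideas. Private neighbors, and the use of many independent choices to drown the messages of a few nodes, come from~\cite{NY,Yu,RT}. Fixing a few elements to make a family well spread is standard in lifting theorems and sunflower lemmas~\cite{GPW,ALWZ}. The gates of Section~\ref{se:hide} are absorbers in the spirit of~\cite{RRS}. Linear structure has been extracted from arbitrary algorithms in~\cite{LNW,HLY}, by different methods and in models where the players do not share their inputs.

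\bigskip
Section~\ref{se:fam} collects facts about families of sets. Section~\ref{se:hide} builds the compensating circuit, and Section~\ref{se:hard} uses it to prove Theorem~\ref{th:main}. Open questions are in Section~\ref{se:concl}.

\section{Dense families of neighborhoods}\label{se:fam}

Fix $r$, $b$ and $n_0$. Let $\Lambda\ge\max(r,b,\log n_0)$ be an integer that exceeds a sufficiently large absolute constant. Put $\delta=\Lambda^{-2}$ and $B=\Lambda^3$, and let each term of the sequence
\[
\Lambda,\quad \ell,\quad h,\quad k,\quad k',\quad m,\quad K,\quad D,\quad M,\quad 1/\rho
\]
be the twentieth power of the previous one. We work with a set $V$ of $n$ nodes, where $\rho^{-2}\le n\le n_0\le2^\Lambda$.

In this section $\Delta$ is either $\ell$ or $D$, and $\gamma=\Delta^{-1/2}$. Let $U\subseteq V$ with $|U|\ge n/2$, and let $\F$ be a nonempty family of $d$-subsets of $U$, with $d\le\Delta$. The \emph{density} of $\F$ in $U$ is $\dens(\F)=|\F|\,d!/|U|^d$. It is the probability that $d$ independent uniform elements of $U$ form a member of $\F$. For $T\subseteq U$ with $|T|\le d$, put
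\[
\F(T)=\{N\setminus T: T\subseteq N\in\F\},\qquad g(T)=\dens(\F(T))/\dens(\F).
\]
If $N$ is a uniform member of $\F$ and $|T|=j$, then
\begin{equation}\label{eq:g}
\Pr[T\subseteq N]=g(T)\,d(d-1)\cdots(d-j+1)/|U|^j .
\end{equation}

\begin{definition}
The family $\F$ is \emph{$a$-flat} if $g(T)\le ae^{\gamma|T|}$ for all $T$. It is \emph{spread} if $\Pr[T\subseteq N]\le(32\Delta/n)^{|T|}$ for all $T$. A set $x\subseteq U$ is \emph{typical} for $\F$ if $|x|\le\Delta^{1/20}$ and $g(x)\ge1/2$.
\end{definition}

By~\eqref{eq:g}, a subfamily containing at least half of a $1$-flat family is $2$-flat, and a $2$-flat family is spread. If $\F$ is $2$-flat and $x$ is typical, then $\F(x)$ is spread too, because $g(x\cup T)/g(x)\le8\cdot2^{|T|}$.

\begin{lemma}\label{le:core}
Suppose that $\dens(\F)\ge2^{-2B}$. Let $U'\subseteq U$ satisfy $|U'|\ge n/2$ and $|U\setminus U'|\le4\delta n$. There is a set $Y$, contained in a member of $\F$ and of size at most $20\delta\Delta$, such that the members of $\F(Y)$ contained in $U'$ form a $1$-flat family of density at least $\dens(\F)/2$ in $U'$.
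\end{lemma}

\begin{proof}
Take $d$ independent uniform elements of $U$. By Chernoff's bound, at least $16\delta\Delta$ of them lie outside $U'$ with probability at most $e^{-8\delta\Delta/3}\le\dens(\F)/2$. Condition on the positions and values of the elements outside $U'$. By averaging, there is a set $Y_1\subseteq U\setminus U'$ of size at most $16\delta\Delta$ such that the family $\F_1$ of members of $\F(Y_1)$ inside $U'$ has density at least $\dens(\F)/2$ in $U'$.

Choose an inclusion-maximal $Y_2\subseteq U'$ with $\dens(\F_1(Y_2))\ge e^{\gamma|Y_2|}\dens(\F_1)$. Maximality makes $\F_1(Y_2)$ $1$-flat. Densities are at most $1$, so $|Y_2|\le(2B+1)/\gamma\le4\delta\Delta$. Take $Y=Y_1\cup Y_2$.
\end{proof}

\begin{lemma}\label{le:typ}
Let $\F$ be $2$-flat, with $d\ge\Delta/2$, and let $\kappa\le\Delta^{1/5}$. Let $X$ be a random set of at most $\Delta^{1/20}$ nodes with $\Pr[T\subseteq X]\le(\kappa/n)^{|T|}$ for all $T\subseteq U$. With probability at least $1-10\kappa\Delta^{-1/4}$, every subset of $X\cap U$ is typical. In particular, at most $\delta^2n/10$ singletons of $U$ are not typical.
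\end{lemma}

\begin{proof}
Order a uniform member of $\F$ at random, and consider the density of the resulting sequence with respect to the uniform measure on $U^d$. It is a symmetric function, so its orthogonal decomposition~\cite[Chapter~8]{OD} has the form $\sum_{S\subseteq[d]}G_{|S|}(a_S)$, with each $G_j$ symmetric and $G_0=1$.

The marginal density of the first $i$ coordinates is $\sum_{S\subseteq[i]}G_{|S|}(a_S)$. By~\eqref{eq:g}, it equals $g(\{a_1,\dots,a_i\})$ on distinct coordinates, and it vanishes elsewhere. It has mean $1$ and is at most $2e^{\gamma i}$, so orthogonality gives $\binom ij\|G_j\|_2^2\le2e^{\gamma i}$. For $1\le j\le\Delta^{1/20}$ take $i=j/\gamma\le d$. This yields $\|G_j\|_2^2\le2(e\gamma)^j$.

For every $x\subseteq X\cap U$ we have $|g(x)-1|\le\sum_{\emptyset\ne T\subseteq X\cap U}|G_{|T|}(T)|$. The expectation of the right side is at most
\[
\sum_{j\ge1}\frac{\kappa^j}{j!}\sqrt2\,(e\gamma)^{j/2}\le5\kappa\sqrt\gamma .
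\]
Markov's inequality proves the first claim. For the second, let $X$ be one uniform node.
\end{proof}

\begin{lemma}\label{le:sample}
Let $\F$ be spread, with $d\ge1$, and let $\Delta^5\le s\le n$. Let $P$ contain each element of $U$ independently with probability $s/n$. With probability at least $1-\exp(-s/\Delta^3)$, the following holds: $|P|\le2s$, and for every set $Z$ of size at most $s/\Delta^3$, the members of $\F$ inside $P\setminus Z$ have density at least $\dens(\F)/16$ in $P$.
\end{lemma}

\begin{proof}
Put $\sigma=s/n$ and fix $Z$. Since $\F$ is spread, at least half of its members avoid $Z$. Let $\mu\ge|\F|\sigma^d/2$ be the expected number of these inside $P$. Let $\Xi$ be the sum of $\Pr[N\cup N'\subseteq P]$ over ordered intersecting pairs of them, including $N=N'$. Then
\[
\Xi/\mu^2\le\sum_{j\ge1}\binom dj(64\Delta/s)^j\le128\Delta^2/s .
\]
Janson's inequality~\cite[Theorem~2.14]{JLR} says that at most $\mu/2$ of them lie in $P$ with probability at most $\exp(-\mu^2/(8\Xi))\le\exp(-s/(1024\Delta^2))$. This event is independent of the event $Z\subseteq P$.

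It suffices to consider sets $Z\subseteq P$, and the sum of $\Pr[Z\subseteq P]$ over all $Z$ of size at most $s/\Delta^3$ is at most $(e\Delta^3)^{s/\Delta^3}$. Also, $|P|\le(1+1/\Delta)\sigma|U|$ except with probability $\exp(-s/(6\Delta^2))$. The total probability of these bad events is at most $\exp(-s/\Delta^3)$. Outside them, the density in question is at least $\dens(\F)/(4e)$.
\end{proof}

\begin{lemma}\label{le:info}
Let $\xi_1,\dots,\xi_j$ be independent uniform bits, and let $F$ be a random variable with at most $2^L$ values. Let $\theta_a$ be the total variation distance between the laws of $F$ given $\xi_a=0$ and given $\xi_a=1$. The average of the $\theta_a$ is at most $\sqrt{2L/j}$.
\end{lemma}

\begin{proof}
Pinsker's inequality gives $I(\xi_a;F)\ge\theta_a^2/2$, and independence gives $\sum_aI(\xi_a;F)\le L$. Apply the Cauchy--Schwarz inequality.
\end{proof}

\section{Hiding edges from the first round}\label{se:hide}

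\subsection{Restricted protocols}

It is convenient to give each node $v$, besides its neighborhood, two \emph{pointers} to elements of $V\cup\{\es,\te\}$. Here $\es$ and $\te$ are two extra vertices that do not take part in the protocol. Only $v$ knows its pointers. By \emph{default} both point to $v$. Let $G^+$ be the graph on $V\cup\{\es,\te\}$ formed by the edges of $G$ and the pointers. The \emph{pointer problem} is to distinguish between two cases: $G^+$ is connected, or $G^+$ has exactly two components and they separate $\es$ from $\te$.

To \emph{tie} two vertices means to make an otherwise unused node point to both. This connects them without changing their inputs.

The next definition is the induction hypothesis. For a graph $H$, we write $H(v)$ for the neighborhood of $v$ in $H$.

\begin{definition}\label{de:system}
Let $0\le t\le r$. A \emph{$t$-system} on $V$ consists of a graph $H$ on $V$, families $\A_v\subseteq\PP_v$ of subsets of $H(v)$, and a protocol with $r-t$ rounds. Members of $\PP_v$ are called \emph{legal} for $v$. The protocol solves the pointer problem whenever all neighborhoods are legal. Its messages have $B$ bits in the first round and $b$ bits afterwards. Moreover:
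\begin{itemize}
\item[(S1)] $|H(v)|\ge(1-10(t+1)\delta)n$. The empty set and all singletons of $H(v)$ are legal for $v$.
\item[(S2)] Let $v$ be a uniform node, and let $X$ consist of $K$ further independent uniform nodes. With probability at least $1-K^{-2}$, every subset of $X\cap H(v)$ is legal for $v$.
\item[(S3)] The members of $\A_v$ have a common size $d_v$, with $(1-40t\delta)D\le d_v\le D$. For every $Z$ with $|Z|\le n/D^4$, the members avoiding $Z$ have density at least $2^{-\beta_t}$ in $H(v)$, where $\beta_t=1+t(b+8)$. With default pointers, the first message of $v$, if there is one, takes at most $2^b$ values on $\A_v$.
\end{itemize}
\end{definition}

Note that $\beta_t\le2\Lambda^2$ and $t\delta\le1/\Lambda$. For the rest of this section, fix a $t$-system with $t<r$. Let $f_v(N)$ be the first message of $v$ on neighborhood $N$ with default pointers. Put $f_v(N)=\bot$ if $N$ is not legal.

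\subsection{Carriers}

We first prepare nodes that can be moved around without changing their messages.

Call $w$ \emph{regular} if the event in (S2) has probability at least $9/10$ given $v=w$. All but $10n/K^2$ nodes are regular. We treat the regular nodes one at a time, giving each a \emph{core} $C_w$ of size at most $\ell$. Let $Z$ be the set of nodes that already lie in $\ell^3$ cores, so that $|Z|\le n/\ell^2$.

With probability at least $1/2$, a sample of $\ell$ independent uniform elements of $H(w)$ forms a legal $\ell$-set avoiding $Z$. Indeed, we may take the first $\ell$ points of the sample $X$ that fall in $H(w)$. Among these $\ell$-sets, keep those with the most frequent message, and apply Lemma~\ref{le:core} with $\Delta=\ell$ and $U'=U=H(w)$. We obtain a core $C_w\subseteq H(w)\setminus Z$ and a $1$-flat family $\F_w$, of sets of size at least $\ell/2$, such that
\[
f_w(C_w\cup N)\ \text{ has the same value, other than $\bot$, for all }N\in\F_w .
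\]
For irregular $w$, put $C_w=\emptyset$.

The \emph{footprint} of $w$ is $\{w\}\cup C_w$. A list of nodes is \emph{scattered} if their footprints are pairwise disjoint. A footprint has at most $\ell+1$ elements, and a node lies in at most $\ell^3+1$ footprints. In particular, each footprint meets at most $K$ footprints, and any set $Z$ meets at most $K|Z|$ footprints.

A regular node $w$ gives two kinds of \emph{carriers}.
\begin{itemize}
\item The carrier $[w]$ has fixed neighbors $C_w$ and family $\F_w$.
\item If $\{p\}$ is typical for $\F_w$, the carrier $[w,p]$ has fixed neighbors $C_w\cup\{p\}$ and family $\F_w(\{p\})$.
\end{itemize}
A \emph{bank} is a list $Q$ of $h$ nodes. To \emph{attach} a carrier to $Q$, we join $w$ to its fixed neighbors and to the first member of its family that is contained in $Q$. The message of $w$ depends neither on the bank nor on the kind of carrier. Unless stated otherwise, the fixed neighbors are leaves, so their neighborhoods are legal by (S1).

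A bank is \emph{universal} if it contains a member of the family of every carrier. A list of $h$ independent uniform nodes is universal with probability at least $1-K^{-2}$. To see this, apply Lemma~\ref{le:sample} with $\Delta=\ell$ and $s=\ell^5$ to each of the at most $n^2$ carriers. Except with probability $K^{-3}$, the list can be coupled so as to contain the random set of that lemma.

For a collection $S$ of carriers, let $F_Q(S)$ be the list of the messages $f_v$ of the nodes $v\in Q$ when $Q$ \emph{holds} $S$, that is, when exactly the carriers of $S$ are attached to $Q$. Formally, the neighborhood of $v$ consists of the nodes $w$ whose chosen member contains $v$; a carrier with no member inside $Q$ is ignored. This defines $F_Q$ on all collections. It takes at most $2^L$ values, where $L=h(B+1)$.

A \emph{draw} is obtained by choosing two uniform nodes $w,p$ and taking $[w]$ or $[w,p]$ according to a fair coin. If that carrier does not exist, the draw is a null carrier, with no nodes or edges. Different draws are treated as different objects.

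Fix a bank $Q_0$. A carrier $o$ is \emph{expressible} by a list of carriers if there are subcollections $S\ni o$ and $S'\not\ni o$ of the list together with $o$ such that $F_{Q_0}(S)=F_{Q_0}(S')$. We then fix the first such pair and write the \emph{relation}
\[
o+A\sim A',\qquad\text{where } A=S\setminus(S'\cup\{o\})\text{ and }A'=S'\setminus S .
\]

\begin{lemma}\label{le:rel}
A draw is expressible by $j$ further independent draws with probability at least $1-L/j$.
\end{lemma}

\begin{proof}
Some value of $F_{Q_0}$ is taken on at least $2^{j+1-L}$ subcollections of the $j+1$ draws. At most $L$ draws belong to all of these or to none of them. Every other draw is expressible by the rest. The claim follows by symmetry.
\end{proof}

A \emph{frame} consists of a bank $Q_0$ and $k$ draws $z_1,\dots,z_k$. If $o$ is expressible by these draws, with relation $o+A\sim A'$, put
\[
\phi(o)=\mathbf 1_{A'}-\mathbf 1_A\in\{-1,0,1\}^k .
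\]
An edge $pq$ of $H$ is \emph{ready} if $[p]$, $[q]$, $[p,q]$ and $[q,p]$ all exist and are expressible by the frame. For a ready edge with $p<q$, define
\[
\Psi(p,q)=\phi([q,p])-\phi([q]),\qquad \Psi(q,p)=-\Psi(p,q).
\]
For a random frame, the expected number of ordered adjacent pairs that are not ready is at most
\begin{equation}\label{eq:ready}
\bigl(20/K^2+\delta^2/5+8L/k\bigr)n^2\le\delta^2n^2/4 ,
\end{equation}
by Lemmas~\ref{le:typ} and~\ref{le:rel}.

A \emph{wire of type $i$} is a list of $k'$ draws. It is \emph{sound} if $z_i$ is expressible by it. In that case, write the relation as $z_i+E_0\sim E_1$. We call $E_0$ the \emph{empty half} of the wire and $E_1$ its \emph{full half}.

\subsection{Gates}

A gate is a bank that holds one half of each of several wires. We say that a wire is full or empty at the gate according to the half it holds. We need two kinds of gates.
\begin{itemize}
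\item A \emph{switch of type $i$} has four wires of type $i$. Its \emph{states} are the six choices in which exactly two wires are full.
\item A \emph{converter} for $(p,q)$ has two wires of each type. It has two states. In state \emph{off} it also holds $[q]$, and in state \emph{on} it also holds $[q,p]$. The halves held in each state are specified in Lemma~\ref{le:moves}.
\end{itemize}

Our goal is that the bank send the same messages in all states. We first connect the states by two kinds of \emph{moves}, each of which leaves the other carriers in place:
\begin{itemize}
\item[(M1)] for a relation $o+A\sim A'$, replace $\{o\}\cup A$ by $A'$, or conversely;
\item[(M2)] replace $[p],[q]$ by $[p,q],[q,p]$.
\end{itemize}

\begin{lemma}\label{le:moves}
Suppose that the wires are sound and, for a converter, that $pq$ is ready. There is a sequence $S_0,\dots,S_J$ of collections of carriers, with $J=3k$, that contains all states of the gate and in which consecutive terms are equal or differ by a move. When a converter goes from off to on, its number of full wires of type $i$ decreases by $\Psi_i(p,q)$.
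\end{lemma}

\begin{proof}
The relation of a wire of type $i$ lets us empty a full wire while producing $z_i$, or fill an empty wire while consuming $z_i$. In a switch, two such moves exchange a full wire and an empty one. Five exchanges visit all six states.

Using one wire of each type, we can \emph{remove} a carrier $o$ with relation $o+A\sim A'$ in the frame. Start with the wires whose types occur in $A$ full and the others empty. Produce the elements of $A$, replace $\{o\}\cup A$ by $A'$, and consume the elements of $A'$. This takes at most $k+1$ moves and changes the vector of numbers of full wires by $\phi(o)$. The reverse sequence \emph{inserts} $o$.

A converter has two sets of $k$ wires, one for a removal and one for an insertion. If $p<q$, remove $[q]$ and insert $[q,p]$. The change is $\phi([q])-\phi([q,p])=-\Psi(p,q)$. If $p>q$, insert $[p]$, apply (M2), and remove $[p,q]$. The change is $\phi([p,q])-\phi([p])=\Psi(q,p)=-\Psi(p,q)$. The two ends of the sequence define the states off and on.
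\end{proof}

The \emph{seed} of a gate consists of the frame, the wires and, for a converter, the pair $(p,q)$. In a \emph{random seed}, all the underlying nodes and coins are independent and uniform. If a seed does not meet the hypotheses of Lemma~\ref{le:moves}, we set all its $S_j$ to be empty.

The \emph{body} of a gate consists of a random bank $Q$ and, for each $j\in\{1,\ldots,J\}$, of $m$ independent random seeds for the same kind of gate. We call these the \emph{copies for step $j$}. Each copy has its own frame, and it has a bit that we may set freely. According to this bit, it attaches to $Q$ either the term $S_{j-1}$ or the term $S_j$ of its own sequence.

The bit of a copy can be flipped without changing any message outside $Q$, provided that the nodes involved are scattered and the banks are universal.
\begin{itemize}
\item Suppose that step $j$ is a move (M1), coming from $F_{Q_0}(S)=F_{Q_0}(S')$. The copy's own bank $Q_0$ holds $S'$ when $Q$ holds $\{o\}\cup A$, and it holds $S$ when $Q$ holds $A'$. The same carriers are present in both cases, and $Q_0$ sends the same messages.
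\item Suppose that step $j$ is a move (M2). The edge $pq$ is added or deleted, and $p$ and $q$ keep their messages.
\end{itemize}
Whenever $[p,q]$ and $[q,p]$ are both present, $p$ and $q$ are adjacent carriers rather than leaves. No step involves $[p]$ together with $[q,p]$, or $[q]$ together with $[p,q]$, except as the two sides of (M2). Nodes of a copy that its step does not need are left unused.

A seed and a body together involve at most $m^2\le K$ sampled nodes. We say that the gate \emph{works} if the following conditions hold.
\begin{itemize}
\item[(G1)] The sampled nodes are scattered.
\item[(G2)] All sampled banks are universal. For each node $v$ of these banks, every set of sampled nodes contained in $H(v)$ is legal for $v$.
\item[(G3)] The wires of the gate are sound.
\item[(G4)] There is one value of $F_Q$ that, for every $j$, is attained when $Q$ holds the gate's own $S_j$ and the bits of the copies are suitably set.
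\end{itemize}

\begin{lemma}\label{le:gate}
A gate with a random seed and a random body works with probability at least $1-k^{-10}$.
\end{lemma}

\begin{proof}
Condition (G1) fails with probability at most $K^3/n$. Condition (G2) fails with probability at most $2m^2/K^2$, by (S2) and the bound for universal banks. Condition (G3) fails with probability at most $2kL/k'$, by Lemma~\ref{le:rel}.

For (G4), fix the seed and the body. Let $\nu_j$ be the law of $F_Q$ when $Q$ holds the gate's own $S_j$ and the copies have independent uniform bits. To compare $\nu_{j-1}$ with $\nu_j$, give the gate's seed a uniform bit too, which selects $S_{j-1}$ or $S_j$. This seed and the $m$ copies for step $j$ are independent and identically distributed, and they enter $F_Q$ symmetrically. Applying Lemma~\ref{le:info} to their $m+1$ bits and averaging over the seeds gives
\[
\mathbb E\,d_{\mathrm{TV}}(\nu_{j-1},\nu_j)\le\sqrt{2L/m}.
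\]
Hence $\sum_jd_{\mathrm{TV}}(\nu_{j-1},\nu_j)<1$, except with probability $J\sqrt{2L/m}$. In that case the laws have a common point in their supports, since
\[
\sum_\omega\min_j\nu_j(\omega)\ge1-\sum_jd_{\mathrm{TV}}(\nu_{j-1},\nu_j)>0 .
\]
The four failure probabilities sum to at most $k^{-10}$.
\end{proof}

The carriers and the bank of the gate's own frame are not used in any state. They occur only in the intermediate terms $S_j$, which serve for the proof. Many gates can therefore share one frame.

\subsection{Circuits}

We use sorting networks with $O(j\log^2j)$ comparators on $j$ lines~\cite{Batcher}. We also use the following form of the local lemma~\cite[Chapter~19]{MR}. Consider events determined by independent variables. Suppose that, for each event, the probabilities of all events sharing a variable with it, itself included, sum to at most $1/4$. Then with positive probability none of them occurs.

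\begin{theorem}\label{th:circuit}
There are a subgraph $H_1$ of $H$, missing at most $\delta^2n^2$ ordered adjacent pairs, and an antisymmetric map $\Psi$ from the ordered edges of $H_1$ to $\{-2,\dots,2\}^k$, with the following property.

Let $R\subseteq V$ with $1\le|R|\le n/K^5$, and let $\Pi\subseteq R$ be a set of \emph{ports} whose cores are disjoint from each other and from $R$. Suppose that each port $q$ has a \emph{partner} $p(q)\in R\cap H_1(q)$. Fix $c\in\Z^k$, and call $I\subseteq\Pi$ \emph{balanced} if
\[
\sum_{q\in I}\Psi(p(q),q)=c .
\]
One can fix pointers for the nodes outside $R$, and associate with every balanced $I$ a graph $G_I$ on $V$ with no edges at $R\setminus\Pi$, so that the following holds when the nodes of $R$ have default pointers.
\begin{itemize}
\item[(a)] If $p(q)$ is added to the neighborhood of each $q\in I$, then every node outside $R\setminus\Pi$ has a legal neighborhood, and its first message does not depend on $I$.
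\item[(b)] In $G_I^+$, the vertices $\es$ and $\te$ are isolated, and every other component contains exactly one node of $R$.
\end{itemize}
\end{theorem}

\begin{proof}
\emph{The frame.} Given a frame, call a switch or a converter \emph{reliable} if, over its random wires and body, it fails to work with probability at most $1/(40k)$. Let $H_1$ consist of the ready edges $pq$ for which the converters for $(p,q)$ and $(q,p)$ are both reliable.

By~\eqref{eq:ready}, Lemma~\ref{le:gate} and Markov's inequality, the expected number of ordered pairs missing from $H_1$ is at most $\delta^2n^2/4+80k^{-9}n^2\le\delta^2n^2/2$. The probability that some type of switch is unreliable is at most $40k^{-8}$. So there is a frame for which all switches are reliable and at most $\delta^2n^2$ pairs are missing. Fix it, together with its map $\Psi$.

\emph{The layout.} Give each port $q$ a converter for $(p(q),q)$. For each type $i$, feed the $2|\Pi|$ converter wires of type $i$ into a sorting network whose comparators are switches of type $i$. Every wire leaves a gate and, unless it is an output of a network, enters another gate. There are at most $K|R|$ gates and wires in all.

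Choose all wires and bodies independently at random. The bad events are these:
\begin{itemize}
\item a given gate fails to work;
\item the footprint of a node sampled for a given wire or body meets $R$ or the core of a port;
\item the footprints of two nodes sampled for two given distinct wires or bodies meet.
\end{itemize}
At most $K^2|R|\le n/K^3$ nodes are sampled. So the events of the last two kinds that involve a given wire or body have total probability at most $2/K$. A wire or body belongs to at most two gates, and an event involves at most $2k+1$ wires and bodies. Since
\[
(2k+1)\Bigl(\frac{2}{40k}+\frac2K\Bigr)\le\frac14 ,
\]
the local lemma gives a choice with no bad event.

\emph{The graphs.} Let $I$ be balanced. Turn on exactly the converters of the ports in $I$. A wire has value $1$ if it is empty at the gate it leaves, and value $0$ if it is full there. The gate it enters, if any, holds the other half.

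By Lemma~\ref{le:moves} and the balance condition, the number of $1$'s entering each network does not depend on $I$. Propagate the values through the networks. A comparator preserves the number of $1$'s, so each switch holds exactly two full halves and is in one of its states. The outputs are sorted, so their values do not depend on $I$. The half of an output wire that no gate holds is left unused.

In each gate, set the bits of the copies so that $F_Q$ takes the value given by (G4). Let $G_I$ be the resulting graph, without the edges from ports to their partners. The set of nodes in use does not depend on $I$. Carriers, leaves and the banks of the copies send constant messages by construction. The bank of each gate does so by (G4). The neighborhoods of bank nodes are legal by (G2). Unused nodes have empty neighborhoods.

Finally, fix $v_0\in R$. Tie all bank nodes in the body of a converter to its port, and all bank nodes in the body of a switch to $v_0$. There are enough unused nodes for these ties. Let the remaining unused nodes outside $R$ point to $v_0$. These pointers do not depend on $I$, so (a) holds. Each carrier in use is attached to exactly one bank, and no edge joins two different gates, so (b) holds.
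\end{proof}

\section{Deciding connectivity in few rounds is hard}\label{se:hard}

\begin{theorem}\label{th:elim}
If $t<r$ and there is a $t$-system on $n$ nodes, where $\rho^{-2}\le n\le n_0$, then there is a $(t+1)$-system on a subset of at least $\rho n/2$ of these nodes.
\end{theorem}

The proof occupies the next three subsections. Take $H_1$ and $\Psi$ from Theorem~\ref{th:circuit}. Write $\beta=\beta_t$ and $\Psi(v,N)=\sum_{q\in N}\Psi(v,q)$. From now on, the lemmas of Section~\ref{se:fam} are used with $\Delta=D$. For a spread family and any set $Z$, a union bound gives
\begin{equation}\label{eq:scat}
\Pr[\text{a uniform member is not scattered or has a footprint meeting }Z]\le\frac{32DK(|Z|+32D)}{n}.
\end{equation}

\subsection{Cells}

We want to fix both the message of a node $p$ and its contribution $\Psi(p,N)$. Fixing the contribution directly could cost $k$ bits of density, which is too much to iterate. Instead we let other nodes make up the difference.

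\begin{definition}
A \emph{cell} for $p$ consists of $M-1$ other nodes called \emph{helpers}, a set of \emph{leaves} $Y_u\subseteq H(u)$ for $u=p$ and for each helper $u$, two sets $N_u^0,N_u^1\subseteq H_1(u)$ for each helper, a $2$-flat family $\B_p$ in $H_1(p)$, and a vector $c_p\in\Z^k$. All these sets of neighbors have size at most $D$, and we require the following.
\begin{itemize}
\item[(C1)] For each helper, $f_u(Y_u\cup N_u^0)=f_u(Y_u\cup N_u^1)\ne\bot$. The value $f_p(Y_p\cup N)$ is the same for all $N\in\B_p$, and it is not $\bot$. The family $\B_p$ has density at least $2^{-\beta-b-2}$, and its members have size at least $d_p-20\delta D$.
\item[(C2)] For every $N\in\B_p$, there are bits $\xi_u$ with $\Psi(p,N)+\sum_u\Psi(u,N_u^{\xi_u})=c_p$, where the sum is over the helpers.
\item[(C3)] The node $p$, the helpers, the sets of leaves, and the footprints of the elements of all sets $N_u^0,N_u^1$ are pairwise disjoint. Their union is the \emph{support} of $p$.
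\end{itemize}
\end{definition}

We will enlarge the supports twice. Their size will always be at most $M^2$.

\begin{lemma}\label{le:cells}
All but $2\delta n$ nodes can be given cells in such a way that each node lies in at most $M^4$ supports.
\end{lemma}

\begin{proof}
Let $V_1$ be the set of nodes $v$ with $|H(v)\setminus H_1(v)|\le\delta n$. Then $|V\setminus V_1|\le\delta n$. We build the cells one at a time. Let $Z$ be the set of nodes that already lie in $M^4$ supports, so that $|Z|\le n/M^2$. As long as $V_1\setminus Z$ contains a batch of $M$ nodes without cells, we give one of them a cell whose support avoids $Z$. This suffices, because $\delta n+n/M^2+M\le2\delta n$.

Treat the nodes $u$ of the batch in turn. Keep the members of $\A_u$ that avoid $Z$, the batch, and the leaves chosen for earlier nodes of the batch. By (S3), they have density at least $2^{-\beta}$. Among them, keep those with the most frequent message, and apply Lemma~\ref{le:core} with $U'=H_1(u)$. This gives $Y_u$ and a $1$-flat family $\B'_u$ of density at least $2^{-\beta-b-1}$.

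For every $u$ in the batch, choose independent uniform $N_u^0,N_u^1\in\B'_u$ and an independent uniform bit $\xi_u$. The sum $\sum_u\Psi(u,N_u^{\xi_u})$ takes at most $(4MD+1)^k\le2^D$ values. Apply Lemma~\ref{le:info} conditionally on the sets, and then average over them. For some $p$ in the batch, the expected distance between the laws of this sum given $\xi_p=0$ and given $\xi_p=1$ is at most $\sqrt{2D/M}\le1/10$. The other nodes of the batch will be the helpers. Put
\[
c_p=\Psi(p,N_p^0)+\sum_{u\ne p}\Psi(u,N_u^{\xi_u}).
\]
With probability at least $9/10$, the vector $c_p$ is also a possible value of the sum when $\xi_p=1$. In other words, $N_p^1$ satisfies (C2).

Applying~\eqref{eq:scat} successively to the helpers' sets shows that, with probability at least $9/10$, condition (C3) holds and the support avoids $Z$. We can therefore fix all choices other than $N_p^1$ so that these two properties hold and at least half of the members of $\B'_p$ satisfy (C2). Let $\B_p$ consist of those members.
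\end{proof}

\subsection{Choosing the surviving nodes}

Call an edge $pq$ of $H_1$ between two nodes with cells \emph{bad} if $\{q\}$ is not typical for $\B_p$ or $\{p\}$ is not typical for $\B_q$. By Lemma~\ref{le:typ}, at most $\delta^2n^2$ ordered pairs are bad. Let $V_2$ consist of the nodes that have a cell and lie on at most $\delta n$ bad edges. Then $|V\setminus V_2|\le3\delta n$. Let $H_2$ be $H_1[V_2]$ without the bad edges. For $p\in V_2$ we have
\[
|H_1(p)\setminus H_2(p)|\le4\delta n,\qquad |H_2(p)|\ge\bigl(1-10(t+1)\delta-5\delta\bigr)n .
\]

Treat the nodes $p\in V_2$ in turn. Let $Z$ be the set of nodes that have already been added to $M^4$ supports during this pass, so that $|Z|\le n/M^2$. By~\eqref{eq:scat}, at least half of the members of $\B_p$ are scattered and have footprints avoiding $Z$ and the support of $p$. Apply Lemma~\ref{le:core} to those members, with $U'=H_2(p)$. We get a set $y_p^*$ and a $1$-flat family $\mathcal C_p\subseteq\B_p(y_p^*)$ of density at least $2^{-\beta-b-4}$ in $H_2(p)$. Add the footprints of the elements of $y_p^*$ to the support of $p$. At the end, each support meets at most $2M^6$ others.

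Let $W_0$ contain each node of $V_2$ independently with probability $\rho$. Let $W$ consist of the nodes of $W_0$ whose supports meet no other support of a node of $W_0$. Put $n'=|W|$ and $H'=H_2[W]$. For $p\in W$, define
\[
\A'_p=\{x\in\mathcal C_p:x\subseteq W\},\qquad
\PP'_p=\A'_p\cup\{x\subseteq H'(p):x\text{ is typical for }\B_p\}.
\]

\begin{lemma}\label{le:W}
For some choice of $W_0$, we have $\rho n/2\le n'\le2\rho n$, and $H',\A',\PP'$ satisfy (S1), (S2) and the size and density conditions of (S3), with $t+1$ in place of $t$.
\end{lemma}

\begin{proof}
We impose four conditions, each of which holds with probability at least $9/10$.

First, $|W_0\setminus W|\le\rho n/M$. This follows from Markov's inequality, as the expectation is at most $2M^6\rho^2n$.

Second, $|W_0|$ and all the numbers $|W_0\cap H_2(p)|$ are within a factor $1\pm\delta$ of their means. This follows from Chernoff's bound. These two conditions give the bounds on $n'$ and the degree bound in (S1). The empty set is typical, and so are the singletons of $H'(p)$ by the definition of $H_2$. Thus (S1) holds.

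Third, the conclusion of Lemma~\ref{le:sample}, with $s=\rho n$, holds for every $\mathcal C_p$. Since $|W_0\setminus W|+n'/D^4\le\rho n/D^3$, this gives density at least $2^{-\beta-b-8}=2^{-\beta_{t+1}}$ in (S3). The members of $\A'_p$ have size at least $d_p-40\delta D$, as required.

For the fourth condition, let $X$ consist of $K$ independent uniform nodes of $W$, with $X=\emptyset$ if $n'<\rho n/2$. Let $e_p$ be the probability, given $W_0$, that some subset of $X\cap H_1(p)$ is not typical for $\B_p$. Conditionally on $p\in W_0$, and averaging over $W_0$, every $T\subseteq H_1(p)$ satisfies
\[
\Pr[T\subseteq X]\le\rho^{|T|}\bigl(2K/(\rho n)\bigr)^{|T|}=(2K/n)^{|T|}.
\]
Lemma~\ref{le:typ} gives $\mathbb E\sum_{p\in W_0}e_p\le20\rho n/K^4$. We require this sum to be at most $200\rho n/K^4$. That is at most $n'/K^2$, so (S2) holds.
\end{proof}

Fix such a set $W$. The next lemma lets each survivor complete its neighborhood using a short list.

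\begin{lemma}\label{le:list}
Each $p\in W$ can be given a scattered set $P_p\subseteq H_1(p)$ and a list of at most $2^{3\Lambda^2}$ subsets of $P_p\cup y_p^*$ with the following properties. The footprints of the elements of the sets $P_p$ are disjoint from each other and from all supports of nodes of $W$. For every $x\in\PP'_p$, some set $y_p(x)$ in the list satisfies $x\cup y_p(x)\in\B_p$. For $x\in\A'_p$, we have $y_p(x)=y_p^*$.
\end{lemma}

\begin{proof}
Treat the nodes of $W$ in turn, adding the footprints of $P_p$ to the support of $p$ once $P_p$ is chosen. The supports of the nodes of $W$ cover at most $2\rho nM^2$ nodes. Let $P_p$ contain each element of $H_1(p)$ independently with probability $D^5/n$. The disjointness requirements fail with probability at most $2\rho M^2D^5K+D^{10}K/n\le1/4$.

There are at most $n^{K+1}\le2^{\Lambda(K+1)}$ typical sets $x$. For each of them, $\B_p(x)$ is spread and has density at least $2^{-\beta-b-3}$. By Lemma~\ref{le:sample} and a union bound, we can choose $P_p$, of size at most $2D^5$, so that the disjointness requirements hold and, for every typical $x$, the members of $\B_p(x)$ inside $P_p$ have density at least $2^{-\beta-b-7}$ in $P_p$.

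Let $d$ be the size of the members of $\B_p$. For each $0\le j\le K$, put in the list $2^{\beta+b+7}D$ sets, each formed by $d-j$ independent uniform elements of $P_p$. The list misses a given $\B_p(x)$ with probability at most $e^{-D}$. So some list meets all of them. Finally, add $y_p^*$ to the list.
\end{proof}

\subsection{Removing a round}

We now turn an input $G'$ on $W$, with neighborhoods legal for $\PP'$ and arbitrary pointers, into a legal input $G$ on $V$.

\paragraph{Realizing the pointers.}
Take a sorting network whose lines are indexed by $W\cup\{\es,\te\}$. The comparators cut the lines into segments. Represent each segment by a new node, and tie the first and last segments of line $v$ to $v$.

Each comparator has four possible \emph{links}, from its two incoming segments to its two outgoing segments. Represent each link by an edge $qq'$ of $H_1$, and tie $q$ and $q'$ to the two segments. We choose these edges so that the footprints of their ends are disjoint from each other and from everything used before. A greedy choice works, because $H_1$ has at least $n^2/4$ edges and only a small fraction of the nodes is ever excluded. Nodes used as segments or ties are taken outside all supports and all these footprints.

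Given the pointers of $G'$, choose a permutation of $W\cup\{\es,\te\}$ whose cycles are the components of the graph formed by those pointers. A sorting network can realize any permutation by setting each comparator straight or crossed. Activate the two corresponding links at each comparator. The active links form disjoint paths that cover all segments and create exactly the connections made by the pointers of $G'$.

\paragraph{The ports.}
The set $\Pi$ consists of three kinds of nodes:
\begin{itemize}
\item the elements of $P_p\cup y_p^*$, with partner $p$, for $p\in W$;
\item the elements of $N_u^0\cup N_u^1$, with partner $u$, for each helper $u$ of a node of $W$;
\item the two ends of each link, each the partner of the other.
\end{itemize}
Tie to $p$ all its helpers and all ports in its support. Let $R$ consist of $W$, its helpers and leaves, the ports, the segments, and the ties introduced in this subsection. Then $|R|\le\rho nM^3\le n/K^5$, and the cores of the ports are disjoint from each other and from $R$. Apply Theorem~\ref{th:circuit} with $c=\sum_{p\in W}c_p$.

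\begin{algorithm}[h!]
\caption{Completion of an input $G'$ on $W$ to an input $G$ on $V$}
\label{al:complete}
\begin{algorithmic}[1]
\REQUIRE $G'$ and its pointers
\STATE keep the edges of $G'$, and give default pointers to the nodes of $W$
\STATE for each $p\in W$, let $y_p=y_p(N_{G'}(p))$, and join $p$ to $Y_p\cup y_p$
\STATE choose the lexicographically first bits $\xi_u$, for all helpers $u$ of nodes of $W$, such that
\[
\textstyle\sum_{p\in W}\Psi(p,y_p)+\sum_u\Psi(u,N_u^{\xi_u})=c
\]
\STATE join each helper $u$ to $Y_u\cup N_u^{\xi_u}$
\STATE add the edges of the links activated by the pointers of $G'$
\STATE let $I$ be the set of ports now adjacent to their partners, and add $G_I$
\RETURN the resulting graph $G$, with the fixed pointers described above
\end{algorithmic}
\end{algorithm}

\begin{proof}[Proof of Theorem~\ref{th:elim}]
We first check that the bits in step~3 of Algorithm~\ref{al:complete} exist. The set $y_p$ is disjoint from $W$, and $N_{G'}(p)\cup y_p\in\B_p$. Sum the equations (C2) over $p\in W$. Every edge of $G'$ is counted once in each direction, so antisymmetry gives
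\[
\sum_{p\in W}\Psi(p,N_{G'}(p))=0 .
\]
What remains is the equation of step~3. The two ends of an active link also contribute opposite vectors. Hence $I$ is balanced.

All neighborhoods in $G$ are legal, and the first messages do not depend on $G'$. For the nodes of $W$ and their helpers, this is (C1). Leaves, segments and ties have constant inputs, which are legal by (S1). All other nodes are covered by Theorem~\ref{th:circuit}(a).

By Theorem~\ref{th:circuit}(b), the graph $G_I^+$ connects every node to $R$ and creates no connection between nodes of $R$. The nodes of $R$ in the cell of $p$, and its ports, are connected to $p$. The links reproduce the pointers of $G'$. Thus every component of $G^+$ meets $W\cup\{\es,\te\}$, and $G^+$ induces on this set the same partition as $G'^+$. The two inputs have the same answer.

The nodes of $W$ now simulate the old protocol on $G$, starting from its fixed first-round transcript. If that was the only round, the answer is already determined. Otherwise, the new first message of $p$ contains its pointers in $G'$, the position of $y_p$ in its list, and its old second message. Node $p$ can compute the latter because it knows $N_G(p)=N_{G'}(p)\cup Y_p\cup y_p$. The total length is at most $2(\Lambda+2)+3\Lambda^2+b\le B$. With default pointers and a neighborhood in $\A'_p$, the first two parts are constant, so the message takes at most $2^b$ values.

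The inputs of the nodes outside $W$ depend only on the sets $y_p$ and on the pointers of $G'$. In particular, step~3 does not look at the edges of $G'$. After the new first round, everyone therefore knows those inputs and can compute all messages of those nodes. In each later round, $p$ just sends its own $b$-bit message. Together with Lemma~\ref{le:W}, this gives a $(t+1)$-system on $W$.
\end{proof}

\subsection{From pointers to connectivity and bipartiteness}

\begin{lemma}\label{le:final}
If $n_0\ge\rho^{-2(r+1)}$, no protocol with $r$ rounds and $b$-bit messages solves the pointer problem on $n_0$-node graphs of maximum degree at most $D$.
\end{lemma}

\begin{proof}
Such a protocol gives a $0$-system. Take $H$ complete, let all neighborhoods of size at most $D$ be legal, and let $\A_v$ consist of those of size exactly $D$. Conditions (S1)--(S3) are immediate.

Since $\rho/2\ge\rho^2$, we can apply Theorem~\ref{th:elim} $r$ times. We obtain a protocol with no rounds on a nonempty set of nodes, so its answer is constant. But the empty graph is legal, and suitable pointers make either answer the correct one.
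\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
Consider a protocol for connectivity on $n$ nodes, with $r'\ge1$ rounds and $b'$-bit messages. We may assume that $n$ is large and $r'\le\log n$. We use it to solve the pointer problem on $n_0=n-2$ nodes.

In a preliminary round, the nodes announce their pointers. Everyone replaces each component of the graph formed by the pointers by a path, taken in increasing order of identifiers. The union $G^*$ of $G$ and these paths has the same components as $G^+$, and its maximum degree is at most $D+2$. The nodes run the given protocol on $G^*$. The neighborhoods of $\es$ and $\te$ are public, so everyone can compute their messages.

For bipartiteness, take $n_0=\lfloor n/2\rfloor-2$. Replace each vertex $v$ of $G^*$ by an edge $v_0v_1$, and each edge $uv$ by the edges $u_0v_1$ and $u_1v_0$. This graph is bipartite, and its components correspond to those of $G^*$. Adding the edge $\es_0\te_0$ creates an odd cycle exactly when $\es$ and $\te$ are connected in $G^*$. If $n$ is odd, attach one more leaf to $\es_1$. The maximum degree is at most $D+4$, and each node simulates its two copies.

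In both cases we solve the pointer problem with $r=r'+1$ rounds and $b=2b'+2\lceil\log n\rceil$ bits. We can take $\Lambda=O(b'+\log n)$. Both $D$ and $1/\rho$ are fixed powers of $\Lambda$. For a large enough constant $C$, we thus have $D+4\le(b'+\log n)^C$, and Lemma~\ref{le:final} gives $n\le(b'+\log n)^{Cr'}$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{co:tight}]
The lower bounds follow from Theorem~\ref{th:main}, since the components or a spanning forest determine connectivity.

For a parameter $s\ge2$, the algorithm of~\cite{JN} computes a spanning forest in $O(\log_sn)$ rounds of $O(\log n)$-bit messages, followed by a stage in which each node lists at most $s$ edges. Take $s=\lceil b^{1/3}\rceil$. With $b$-bit messages, the last stage takes $O(1+b^{-2/3}\log n)$ rounds, so the total is $O(\log n/\log b)$. Bipartiteness is decided by running this algorithm on the bipartite double cover: a graph is bipartite exactly when no vertex has its two copies in the same component.
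\end{proof}

\section{Conclusion and open questions}\label{se:concl}

We have determined, up to a constant factor, how many rounds a deterministic referee needs for connectivity and bipartiteness, for every message length of at least $\log n$ bits. The hard graphs have degree polynomial in $b+\log n$. Such a degree is necessary, since a node of degree at most $b/\log n$ can send its whole neighborhood.

The constant in the exponent remains open. Is the message length $n^{1/r}$ of~\cite{MT} optimal up to lower-order factors when $r\ge2$? Our proof loses large powers at several places, and for $r=1$ it is much weaker than the bound of~\cite{RT}.

The multi-round model sketched in~\cite{Becker} also lets a node send private messages to its neighbors. Our argument does not cover this, because it keeps one message per node constant rather than one message per edge. It would be interesting to know whether such messages reduce the number of rounds needed for connectivity.

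\end{document}
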